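\documentclass{amsart}

\usepackage{amssymb}
\usepackage{url}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{theononum}{Theorem}

\numberwithin{equation}{section}

\newcommand{\de}{\colon}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Lie}{\mathbb{L}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\bd}{\bar{d}}
\newcommand{\ser}{(\!(t)\!)}
\newcommand{\ori}{{\textstyle\int}}
\DeclareMathOperator{\cat}{cat}
\DeclareMathOperator{\Ann}{Ann}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\coker}{coker}

\begin{document}
\title[Homotopy Lie algebra of Poincar\'e duality spaces]{Homotopy Lie algebra of Poincar\'e duality spaces of category three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a simply connected Poincar\'e duality space of rational category at most three, for instance any simply connected closed manifold of dimension at most seven. We prove the Avramov--F\'elix conjecture for $X$: either $X$ is rationally elliptic, or its homotopy Lie algebra contains a free Lie algebra on two generators. The same proof settles the conjecture for Gorenstein local rings with $\m^4=0$, in every characteristic.
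\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a simply connected finite complex. It is rationally elliptic if the Lie algebra $\pi_\star(\Omega X)\otimes\Q$ is finite dimensional, and rationally hyperbolic otherwise. Avramov and F\'elix conjectured that, in the second case, this Lie algebra contains a free graded Lie algebra $\Lie(u,v)$ on two homogeneous generators (see~\cite{av82} and~\cite[\S 39]{fht}). The conjecture has an algebraic twin, about the homotopy Lie algebra $\pi^\star(R)$ of a local ring $R$ that is not a complete intersection.

Avramov~\cite{av82} proved the algebraic conjecture for rings of codepth at most three and for Gorenstein rings of codepth four. B\o gvad and Jacobsson~\cite{bj} treated Lie algebras of depth one. Debongnie~\cite{de07} proved the topological conjecture for complements of subspace arrangements with a geometric lattice, by finding retracts of their cohomology algebras. For closed manifolds, removing a point usually creates a free Lie ideal~\cite{hl}, but this ideal dies in the manifold itself. If the manifold is $(m-1)$-connected and of dimension less than $3m$, the complement of a point is rationally a wedge of spheres and the loop space can be computed (see~\cite{st} and its references). This covers the simply connected manifolds of dimension at most five.

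From dimension six on, there is no list of cases to go through, since every cubic form occurs rationally as the cup product form of a six-manifold~\cite{wa66}. In the same way, Gorenstein rings with $\m^4=0$ can have transcendental Poincar\'e series~\cite{bo83}. We prove the conjecture for both classes. Our main result is the following.

\begin{theononum}
Let $X$ be a simply connected space whose rational cohomology satisfies Poincar\'e duality, and such that $\cat_0 X\leq 3$. If $X$ is rationally hyperbolic, then there is an injective morphism $\Lie(u,v)\to\pi_\star(\Omega X)\otimes\Q$. More precisely, for all large $N$, the $N$-connected cover of $X$ retracts rationally onto a wedge of infinitely many spheres.
\end{theononum}

The theorem applies to every $(m-1)$-connected closed manifold of dimension less than $4m$, where $m\geq2$. In particular it applies to all simply connected closed manifolds of dimension six or seven, such as the simply connected smooth projective threefolds. No formality is assumed. Its algebraic counterpart is the following.

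\begin{theononum}
Let $(R,\m)$ be a Gorenstein local ring with $\m^4=0$. If $R$ is not a complete intersection, then there is an injective morphism $\Lie(u,v)\to\pi^\star(R)$.
\end{theononum}

We do not prove the conjecture for all finite complexes, nor for all closed manifolds. The first manifolds left out are those of dimension eight with a class of degree two whose fourth power is nonzero.

The plan is borrowed from the topology of three-manifolds. There, a map to the circle either behaves like a fibration~\cite{mi68,st62}, or has a kernel so big that a free subgroup appears, by a theorem of Bieri and Strebel~\cite{bs}. Wasserman~\cite{wa98} proved a version of that theorem for finitely presented Lie algebras. These results do not apply to a homotopy Lie algebra, which need not be finitely generated and does not determine the space. We work instead in the minimal model, where word length plays the part of dimension. The last step, which extracts a free Lie algebra from cocycles with trivial products, goes back to~\cite{av82} and is also used in~\cite{de07}.

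Section~\ref{sec:models} describes the minimal models of spaces and of rings in a common language. In section~\ref{sec:general}, we remove the generators of a model one at a time, and we introduce a twisted differential. The theorems are proved in section~\ref{sec:main}, with the help of lemmas collected in section~\ref{sec:technical}.

\section{Minimal models of spaces and rings}\label{sec:models}

Let $k$ be a field. Our algebras are graded commutative $k$-algebras in which elements of odd degree have square zero. Differentials have degree $+1$. We write $|a|$ for the degree of $a$ and $\|a\|$ for the absolute value of this degree. A \emph{minimal algebra} is a differential algebra $M=(\Lambda V,d)$, with $V$ of finite type and $dV\subset\Lambda^{\geq2}V$, of one of two kinds:
\begin{itemize}
\item[(T)] $k$ has characteristic zero and $V=V^{\geq 2}$;
\item[(R)] $k$ is arbitrary and $V=V^{\leq -1}$.
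\end{itemize}
Its \emph{homotopy Lie algebra} $L_M$ is the shifted dual of $V$, with the operations dual to the quadratic part of $d$. A morphism $M\to M'$ induces a morphism $L_{M'}\to L_M$, dual to its linear part. See~\cite[\S 21]{fht} for (T) and~\cite[\S 10]{av98} for (R).

Choose a basis $x_1,x_2,\dotsc$ of $V$ with $\|x_1\|\leq\|x_2\|\leq\dotsb$. For degree reasons, $dx_i\in\Lambda(x_1,\dotsc,x_{i-1})$. Hence each quotient $M_i=M/(x_1,\dotsc,x_i)$ is again a minimal algebra. We write $M\langle N\rangle$ for the quotient by all the $x_i$ with $\|x_i\|\leq N$. The Lie algebra $L_{M\langle N\rangle}$ is an ideal of finite codimension in $L_M$.

We say that $M$ is \emph{large} if, for all sufficiently big $N$, there is a morphism $\psi\de M'\to M\langle N\rangle$ of minimal algebras such that $L_{M'}$ is free on infinitely many generators and $L_{M\langle N\rangle}\to L_{M'}$ is surjective. A surjection onto a free Lie algebra splits, so $L_M$ then contains $\Lie(u,v)$. If some $M_i$ is large, so is $M$.

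We say that $M$ \emph{satisfies Poincar\'e duality} if $H(M)$ is finite dimensional and carries a homogeneous linear form $\ori$ for which the pairing $(h,h')\mapsto\ori hh'$ is nondegenerate. This form is unique up to a scalar. The \emph{Toomer invariant} $e(M)$ is then the largest integer $p\geq0$ such that $\ori[z]\neq0$ for some cocycle $z\in\Lambda^{\geq p}V$.

The Sullivan minimal model $M$ of a simply connected space $X$ of finite rational type is of kind (T). We have $L_M=\pi_\star(\Omega X)\otimes\Q$, and $M\langle N\rangle$ is the minimal model of the $N$-connected cover of $X$. If $\cat_0X\leq p$, then every cocycle in $\Lambda^{>p}V$ is a coboundary~\cite[\S 29]{fht}. So $e(M)\leq\cat_0X$ when $M$ satisfies Poincar\'e duality.

Now let $(R,\m,k)$ be a noetherian local ring. Write its completion as $Q/\mathfrak a$, where $(Q,\n)$ is regular and $\mathfrak a\subset\n^2$. The minimal model $Q[Y]\to Q/\mathfrak a$ is a quasi-isomorphism, where $Y$ is a set of exterior and polynomial variables of positive homological degrees and $dY\subset(\n,Y)^2$. The quotient $k[Y]=Q[Y]/\n Q[Y]$ is a minimal algebra of kind (R). We use the following facts.
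\begin{itemize}
\item We have $L_{k[Y]}=\pi^{\geq2}(R)$, and $H(k[Y])$ is the Koszul homology algebra of $R$ (see~\cite{av84} and~\cite[\S\S 7.2, 10.2]{av98}).
\item The set $Y$ is finite if and only if $R$ is a complete intersection~\cite{gu71}.
\item If $R$ is Gorenstein, then $k[Y]$ satisfies Poincar\'e duality~\cite{ag}. Its top homological degree is the codepth $\operatorname{edim}R-\operatorname{depth}R$.
\end{itemize}

\section{General situation}\label{sec:general}

Let $M=(\Lambda V,d)$ be a minimal algebra with $V\neq0$. Put $x=x_1$, so that $dx=0$, and let $W$ be the span of the other generators. Then $M_1=(\Lambda W,\bd)$. We denote by $\rho\de H(M)\to H(M_1)$ the map induced by the projection. The first two lemmas are forms of the usual behaviour of Poincar\'e duality in a fibration, in which we keep track of word length.

\begin{lemma}\label{lem:even}
Suppose that $|x|$ is even. If $M$ satisfies Poincar\'e duality, then so does $M_1$, and $e(M_1)\leq e(M)$.
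\end{lemma}
\begin{proof}
Put $H=H(M)$. Multiplication by $x$ is injective on $M$, with cokernel $M_1$. This gives an exact sequence
\[
0\to H/xH\xrightarrow{\ \rho\ }H(M_1)\xrightarrow{\ \delta\ }\Ann_H(x)\to0 .
\]
If $z\in\Lambda W$ is a $\bd$-cocycle and $dz=xz'$, then $\delta[z]=[z']$. We have $\delta(\rho(h)y)=\pm h\,\delta(y)$. The space $H(M_1)$ is finite dimensional, and we give it the form $\ori_1=\ori\circ\,\delta$.

Let $y\in H(M_1)$ be homogeneous and nonzero. If $\delta y\neq0$, choose $h$ with $\ori h\,\delta y\neq0$; then $\ori_1\rho(h)y\neq0$. If $\delta y=0$, then $y=\rho(h)$ with $h\notin xH$. Since $xH$ is the orthogonal of $\Ann_H(x)$, there is $y'$ with $\ori h\,\delta y'\neq0$; then $\ori_1yy'\neq0$. So $M_1$ satisfies Poincar\'e duality.

Finally, if $z\in\Lambda^{\geq p}W$, then $dz\in\Lambda^{\geq p+1}V$, and so $z'\in\Lambda^{\geq p}V$. Hence $e(M_1)\leq e(M)$.
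\end{proof}

When $|x|$ is odd, we write
\[
dz=\bd z+x\,\theta(z),\qquad z\in\Lambda W .
\]
The map $\theta$ is a derivation of $\Lambda W$ that commutes with $\bd$, and $\theta(W)\subset\Lambda^{\geq1}W$. Its degree $1-|x|$ is even. It is negative in case (T) and positive in case (R), so $\theta$ strictly lowers $\|\cdot\|$ in both cases. The Wang sequence is the exact sequence
\begin{equation}\label{eq:wang}
H(M_1)\xrightarrow{\ \theta\ }H(M_1)\xrightarrow{\ x\cdot\ }H(M)\xrightarrow{\ \rho\ }H(M_1)\xrightarrow{\ \theta\ }H(M_1).
\end{equation}

\begin{lemma}\label{lem:odd}
Suppose that $|x|$ is odd and that $H(M_1)$ is finite dimensional. If $M$ satisfies Poincar\'e duality, then so does $M_1$, and $e(M_1)\leq e(M)-1$.
\end{lemma}
\begin{proof}
Let $J=\ker\rho=x\cdot H(M_1)$. We have $J^2=0$ and, by~\eqref{eq:wang},
\[
\dim J=\dim\coker\theta=\dim\ker\theta=\dim H(M)-\dim J .
\]
Therefore $J$ is its own orthogonal. Put $\ori_1y=\ori x\cdot y$ for $y\in H(M_1)$. Since $\ori_1\circ\,\theta=0$ and $\theta$ is a derivation, the kernel of the pairing defined by $\ori_1$ is stable under $\theta$.

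Suppose that this kernel is nonzero. As $\theta$ is nilpotent, it contains a homogeneous element $y\neq0$ with $\theta y=0$. Then $y=\rho(h)$ with $h\notin J$. So there is $y'\in H(M_1)$ with $\ori h\,(x\cdot y')\neq0$. But this number is $\pm\ori_1yy'$, a contradiction. Thus $M_1$ satisfies Poincar\'e duality.

The inequality holds because a $\bd$-cocycle $z\in\Lambda^{\geq p}W$ gives a $d$-cocycle $xz\in\Lambda^{\geq p+1}V$.
\end{proof}

When $V$ is infinite dimensional, these lemmas cannot be applied forever.

\begin{proposition}\label{prop:stop}
Suppose that $M$ satisfies Poincar\'e duality and that $\dim V=\infty$. Then there is an index $i\geq0$ such that $M_i$ satisfies Poincar\'e duality, $e(M_i)\leq e(M)$, the degree of $x_{i+1}$ is odd, and $H(M_{i+1})$ is infinite dimensional.
\end{proposition}
\begin{proof}
Suppose that every $H(M_i)$ is finite dimensional. By lemmas~\ref{lem:even} and~\ref{lem:odd}, at most $e(M)$ of the $x_i$ have odd degree. Then some $M_i$ is a polynomial algebra on infinitely many generators of even degree. Its differential is zero, which is a contradiction.

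So there is a smallest $i$ such that $H(M_{i+1})$ is infinite dimensional. The two lemmas show that $M_i$ satisfies Poincar\'e duality with $e(M_i)\leq e(M)$. Lemma~\ref{lem:even} shows that $|x_{i+1}|$ is odd.
\end{proof}

From now on, $x=x_1$ has odd degree. Let $t$ be a variable of even degree $1-|x|$. For a differential $M$-module $P$, let $P\ser$ be the graded vector space whose elements of degree $q$ are the formal series
\[
a=\sum_{j\geq j_0}a_jt^j,\qquad a_j\in P^{\,q-j|t|}.
\]
As $j$ grows, the degree of $a_j$ tends to $+\infty$ in case (T) and to $-\infty$ in case (R). Since $dx=0$ and $x^2=0$, the two operators
\[
d_+=d+tx,\qquad d_-=d-tx
\]
are differentials on $P\ser$. They are exchanged when the generator $x$ is replaced by $-x$, so every statement about $d_+$ has a counterpart for $d_-$. In the algebra $M\ser$, we have
\begin{equation}\label{eq:leibniz}
d(aa')=(d_+a)\,a'+(-1)^{|a|}a\,(d_-a').
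\end{equation}
Each element of $M\ser$ is uniquely of the form $a=\alpha+x\beta$ with $\alpha,\beta\in(\Lambda W)\ser$, and
\begin{equation}\label{eq:twisted}
d_+(\alpha+x\beta)=\bd\alpha+x\,(\theta\alpha+t\alpha-\bd\beta).
\end{equation}
We write $\alpha^{(p)}$ for the component of word length $p$ of $\alpha$. A homogeneous cocycle $a=\alpha+x\beta$, for $d_+$ or for $d_-$, will be called \emph{spherical} if $\alpha^{(1)}\neq0$.

\begin{lemma}\label{lem:sph}
Let $a=\alpha+x\beta$ be a homogeneous $d_+$-cocycle. Then $\alpha^{(0)}=0$. Moreover:
\begin{enumerate}
\item if $a$ is spherical, then $\alpha^{(1)}_j\neq0$ for all large $j$;
\item if $a$ is not spherical, then it is cohomologous to a $d_+$-cocycle whose coefficients all lie in $\Lambda^{\geq2}V$.
\end{enumerate}
\end{lemma}
\begin{proof}
By~\eqref{eq:twisted}, the series $\theta\alpha+t\alpha=\bd\beta$ has its coefficients in $\Lambda^{\geq2}W$. In word length zero, this says that $\alpha^{(0)}=0$. In word length one, it says that $\theta_1\alpha^{(1)}_{j+1}=-\alpha^{(1)}_{j}$, where $\theta_1\de W\to W$ is the linear part of $\theta$. This proves (1). For (2), take $a-d_+(t^{-1}\beta^{(0)})=\alpha+x(\beta-\beta^{(0)})$.
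\end{proof}

\section{Main result}\label{sec:main}

We keep the notation of section~\ref{sec:general}, with $|x|$ odd. The first proposition turns a spherical cocycle into a free Lie algebra. It needs neither duality nor a bound on the category, so it is a criterion for arbitrary finite complexes and local rings. The second proposition uses duality to produce a spherical cocycle.

\begin{proposition}\label{prop:a}
Suppose that $H(M)$ is finite dimensional. If $M\ser$ contains a spherical cocycle, then $M$ is large.
\end{proposition}
\begin{proof}
We may assume that the spherical cocycle $a=\alpha+x\beta=\sum a_jt^j$ is a $d_+$-cocycle. This means that $da_j=-xa_{j-1}$ for every $j$. Let $q_j=|a|-j|t|$ be the degree of $a_j$.

By lemma~\ref{lem:trunc}, there is an acyclic differential ideal $I\subset M$ that contains every homogeneous element with $\|\cdot\|$ big enough. Choose $m$ such that $a_j\in I$ for all $j>m$. Increasing $m$, we may assume that $q_m$ has the same sign as the degrees of $V$. Let $N$ be any integer with $N\geq|q_m|$ and $N\geq\|x\|$. Lemma~\ref{lem:cover} gives an extension $M\subset E$, a quasi-isomorphism $p\de E\to M\langle N\rangle$, and an element $\bar x\in E$ with divided powers $\bar x^{(i)}$, such that
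\[
d\bar x^{(i)}=x\bar x^{(i-1)}\quad\text{and}\quad p(\bar x^{(i)})=0\qquad\text{for }i\geq1 .
\]
Moreover, the ideal $IE$ is acyclic.

\emph{Step 1: removing the first coefficients of $a$.} We construct elements $b_j\in E$ for $j\leq m$, equal to zero for $j\ll0$, such that
\[
db_j=a_j-xb_{j-1}.
\]
Suppose that this is done up to $j-1$. The right hand side is a cocycle, because
\[
d(a_j-xb_{j-1})=-xa_{j-1}+x(a_{j-1}-xb_{j-2})=0 .
\]
If $q_j$ has the sign opposite to the degrees of $V$, this cocycle is zero. It is also zero if $q_j=0$, because $E^0=k$ and $a_j$ has no constant term by lemma~\ref{lem:sph}. In the remaining case $0<|q_j|\leq N$. Then $H^{q_j}(E)=H^{q_j}(M\langle N\rangle)=0$, and the cocycle is a coboundary. So $b_j$ exists.

Put $a'=a-d_+\big(\sum_{j\leq m}b_jt^j\big)$. This is a $d_+$-cocycle of $E\ser$, and
\[
a'=(a_{m+1}-xb_m)\,t^{m+1}+\sum_{j>m+1}a_jt^j .
\]

\emph{Step 2: untwisting.} The series $g=\sum_{i\geq0}\bar x^{(i)}t^i$ has degree zero and satisfies $dg=txg$. Hence $d(ga')=g\,d_+a'=0$. In other words, the coefficients
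\[
c_j=\sum_{i\geq0}\bar x^{(i)}a'_{j-i},\qquad j>m,
\]
of $ga'$ are ordinary cocycles of $E$. Their degrees $q_j$ are pairwise distinct.

Since $a_j\in I$ for $j>m$, we have
\[
c_j\equiv-x\,b_m\,\bar x^{(j-m-1)}\pmod{IE}.
\]
As $x^2=0$, all the products $c_jc_{j'}$ lie in $IE$, including those with $j=j'$. On the other hand, $p(c_j)=p(a_j)$. When $|q_j|>N$, the linear part of this element is $\alpha_j^{(1)}$, which is nonzero for all large $j$ by lemma~\ref{lem:sph}. We can therefore apply lemma~\ref{lem:wedge} to the ideal $IE$ and to the cocycles $c_j$ with $j$ large. It gives the required morphism $\psi\de M'\to M\langle N\rangle$.
\end{proof}

\begin{proposition}\label{prop:b}
Suppose that $M$ satisfies Poincar\'e duality with $e(M)\leq3$, and that $H(M_1)$ is infinite dimensional. Then $M\ser$ contains a spherical cocycle.
\end{proposition}
\begin{proof}
We first show that $H(M\ser,d_+)\neq0$. By~\eqref{eq:wang}, the cokernel of $\theta$ on $H(M_1)$ is finite dimensional. So there is an integer $n_0$ such that every homogeneous class $y$ with $\|y\|\geq n_0$ is in the image of $\theta$. Since $H(M_1)$ is infinite dimensional and of finite type, we can choose such a class $y_0\neq0$. We then choose successively $y_1,y_2,\dotsc$ with $\theta y_j=-y_{j-1}$, which is possible because $\|y_j\|$ increases with $j$. Put also $y_{-j}=(-\theta)^jy_0$, which is zero for large $j$.

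Let $\alpha_j$ be a $\bd$-cocycle representing $y_j$, with $\alpha_j=0$ for $j\ll0$. Write $\theta\alpha_j+\alpha_{j-1}=\bd\beta_j$, with $\beta_j=0$ for $j\ll0$. By~\eqref{eq:twisted}, the series $a=\sum(\alpha_j+x\beta_j)t^j$ is a $d_+$-cocycle. The same formula shows that it is not a coboundary, since $y_0\neq0$.

By lemma~\ref{lem:dual}, there is a $d_-$-cocycle $a'$ such that $\ori[aa']\neq0$. By~\eqref{eq:leibniz}, this value depends only on the classes of $a$ and $a'$. Suppose that neither $a$ nor $a'$ is spherical. By lemma~\ref{lem:sph}, we may then assume that both have their coefficients in $\Lambda^{\geq2}V$. The coefficients of $aa'$ are $d$-cocycles in $\Lambda^{\geq4}V$. Since $e(M)\leq3$, the form $\ori$ vanishes on all of them, a contradiction.
\end{proof}

This is the only place where the number three is used. We can now prove the algebraic form of the result.

\begin{theorem}\label{theo:main}
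Let $M=(\Lambda V,d)$ be a minimal algebra that satisfies Poincar\'e duality, with $e(M)\leq3$. Then either $V$ is finite dimensional, or $M$ is large. In the second case, there is an injective morphism $\Lie(u,v)\to L_M$.
\end{theorem}
\begin{proof}
Suppose that $V$ is infinite dimensional, and let $i$ be given by proposition~\ref{prop:stop}. The algebra $M_i$, with its first generator $x_{i+1}$, satisfies the hypotheses of proposition~\ref{prop:b}. So $M_i\ser$ contains a spherical cocycle. By proposition~\ref{prop:a}, the algebra $M_i$ is large, and so is $M$.
\end{proof}

\begin{theorem}\label{theo:space}
Let $X$ be a simply connected space whose rational cohomology satisfies Poincar\'e duality. Suppose that $\cat_0X\leq3$, or that $X$ is $(m-1)$-connected of formal dimension less than $4m$. The following conditions are equivalent:
\begin{enumerate}
\item $X$ is rationally hyperbolic;
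\item for all large $N$, the $N$-connected cover of $X$ retracts rationally onto a wedge of infinitely many spheres;
\item there is an injective morphism $\Lie(u,v)\to\pi_\star(\Omega X)\otimes\Q$.
\end{enumerate}
\end{theorem}
\begin{proof}
Let $M=(\Lambda V,d)$ be the minimal model of $X$. Under the first hypothesis, $e(M)\leq\cat_0X\leq3$. Under the second, $\Lambda^{\geq4}V$ is zero in degrees less than $4m$, and again $e(M)\leq3$.

If (1) holds, then $M$ is large by theorem~\ref{theo:main}. The algebra $M'$ that comes from lemma~\ref{lem:wedge} is the minimal model of a wedge of infinitely many spheres. So $\psi$ is realized by a map from the rationalized $N$-connected cover to the rationalized wedge, and this map is surjective on homotopy groups. Lifting the inclusion of each sphere gives a section up to homotopy. This proves (2).

The homotopy Lie algebra of a wedge of spheres is free, so (2) implies (3). Finally, (3) implies (1) because $\Lie(u,v)$ is infinite dimensional.
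\end{proof}

\begin{theorem}\label{theo:ring}
Let $(R,\m)$ be a Gorenstein local ring that is not a complete intersection, and let $H_\star$ be its Koszul homology. Suppose that $\m^4=0$, or that $R$ has codepth at most five and $(H_1)^3=0$. Then there is an injective morphism $\Lie(u,v)\to\pi^\star(R)$.
\end{theorem}
\begin{proof}
The minimal algebra $k[Y]$ satisfies Poincar\'e duality and $Y$ is infinite. By theorem~\ref{theo:main}, it is enough to show that $e(k[Y])\leq3$. When $\m^4=0$, this is lemma~\ref{lem:loewy}.

In the other case, the form $\ori$ lives in homological degree at most five. A monomial of length at least four in such a degree is the product of three variables of degree one and of an element of degree at most two. All these factors are cycles, because the differential is decomposable. So the class of the monomial lies in $(H_1)^3H_\star=0$.
\end{proof}

\section{Technical results}\label{sec:technical}

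This section proves the lemmas used in section~\ref{sec:main}. Throughout, $M=(\Lambda V,d)$ is a minimal algebra. Whenever $t$ or $x$ appears, $x=x_1$ is assumed to have odd degree.

\begin{lemma}\label{lem:trunc}
If $H(M)$ is finite dimensional, then $M$ has an acyclic differential ideal $I$ that contains every homogeneous element $a$ with $\|a\|$ big enough. In particular, $M/I$ is finite dimensional.
\end{lemma}
\begin{proof}
Choose $n\geq1$ such that $H^q(M)=0$ for $|q|>n$. In case (T), take $I=M^{>n}\oplus C$, where $C$ is a complement of the cocycles in $M^n$. In case (R), take $I=M^{<-n}\oplus d(M^{-n-1})$. Both are acyclic subcomplexes. They are ideals because $M^0=k$ and all the other degrees of $M$ have the same sign.
\end{proof}

\begin{lemma}\label{lem:acyclic}
If $P$ is an acyclic differential $M$-module, then $P\ser$ is acyclic for $d_+$ and for $d_-$. Consequently, a quasi-isomorphism of $M$-modules induces quasi-isomorphisms of the twisted complexes.
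\end{lemma}
\begin{proof}
Let $a=\sum_{j\geq j_0}a_jt^j$ be a $d_+$-cocycle. Put $b_j=0$ for $j<j_0$, and choose $b_j$ inductively so that $db_j=a_j-xb_{j-1}$. This is possible because the right hand side is a cocycle, by the computation in step~1 of proposition~\ref{prop:a}. Then $a=d_+(\sum b_jt^j)$. For the last assertion, apply this to the mapping cone.
\end{proof}

Let $K=k[t,t^{-1}]$. Every graded $K$-module is free. If $H(M)$ is finite dimensional, then $H(M\ser,d)=H(M)\otimes K$, and we extend $\ori$ to a $K$-linear map from this module to $K$.

\begin{lemma}\label{lem:dual}
If $M$ satisfies Poincar\'e duality, then the pairing
\[
H(M\ser,d_+)\times H(M\ser,d_-)\to K,\qquad([a],[a'])\mapsto\ori[aa'],
\]
is nondegenerate.
\end{lemma}
\begin{proof}
The pairing is well defined by~\eqref{eq:leibniz}. Let $A=M/I$, with $I$ as in lemma~\ref{lem:trunc}. By lemma~\ref{lem:acyclic}, we may replace $M$ by $A$. Since $A$ is finite dimensional, $A\ser=A\otimes K$.

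Represent $\ori$ by a homogeneous linear form on $A$ that vanishes on coboundaries. Let $A^\vee=\Hom_k(A,k)$, with the structure of differential $A$-module given by
\[
(df)(b)=-(-1)^{|f|}f(db),\qquad(af)(b)=(-1)^{|a||f|}f(ab).
\]
The map $D\de A\to A^\vee$ defined by $D(a)(b)=\ori ab$ is a morphism of differential $A$-modules, of the same degree as $\ori$. It is a quasi-isomorphism by Poincar\'e duality. By lemma~\ref{lem:acyclic}, it induces a quasi-isomorphism
\[
(A\otimes K,d_+)\to(A^\vee\otimes K,d_+).
\]
The two formulas above give $d_+f=-(-1)^{|f|}f\circ d_-$. So the target is the $K$-dual of the complex $(A\otimes K,d_-)$. As every graded $K$-module is free, its cohomology is the $K$-dual of $H(A\otimes K,d_-)$.
\end{proof}

The next lemma is the standard model of a connected cover (see~\cite[\S 7.2]{av98} for case (R)). We recall its proof to fix the properties that we use.

\begin{lemma}\label{lem:cover}
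Let $N\geq\|x\|$. There is a differential algebra $E\supset M$, with $E^0=k$ and with all other degrees of the same sign as those of $V$, such that:
\begin{enumerate}
\item the projection $M\to M\langle N\rangle$ extends to a surjective quasi-isomorphism $p\de E\to M\langle N\rangle$;
\item there are elements $\bar x^{(i)}\in E$ of degree $i(|x|-1)$, with $\bar x^{(0)}=1$, such that $d\bar x^{(i)}=x\bar x^{(i-1)}$ and $p(\bar x^{(i)})=0$ for $i\geq1$;
\item if $I$ is an acyclic differential ideal of $M$, then $IE$ is acyclic.
\end{enumerate}
\end{lemma}
\begin{proof}
We construct surjective quasi-isomorphisms $E_i\to M_i$, starting from $E_0=M$. The generator $x_i$ is a cocycle of $M_{i-1}$, so it lifts to a cocycle $z_i\in E_{i-1}$. We take $z_1=x$. Let $E_i=E_{i-1}\langle\bar x_i\rangle$, with $d\bar x_i=z_i$. Here $\bar x_i$ has degree $|x_i|-1$; it is an exterior variable if this degree is odd and a divided power variable if it is even. Consider the surjections
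\[
E_{i-1}\langle\bar x_i\rangle\to M_{i-1}\langle\bar x_i\rangle\to M_i ,
\]
where the second one sends $x_i$ and the positive divided powers of $\bar x_i$ to zero. The first is a quasi-isomorphism, as one sees by filtering by the powers of $\bar x_i$. The second is obtained by tensoring the quasi-isomorphism $\Lambda(x_i)\langle\bar x_i\rangle\to k$ with the semifree $\Lambda(x_i)$-module $M_{i-1}$. So it is a quasi-isomorphism too.

Let $r$ be such that $M_r=M\langle N\rangle$, and put $E=E_r$ and $\bar x=\bar x_1$. Properties (1) and (2) hold by construction. Since $E$ is a semifree $M$-module, $IE=I\otimes_ME$ is acyclic.
\end{proof}

\begin{lemma}\label{lem:wedge}
Let $p\de E\to M$ be a morphism of differential algebras and let $J$ be an acyclic differential ideal of $E$. Let $(c_j)$ be an infinite family of cocycles of $E$, of pairwise distinct degrees. Suppose that all the products $c_jc_{j'}$ lie in $J$, and that each $p(c_j)$ has a nonzero linear part. Then there is a morphism of minimal algebras $\psi\de M'\to M$ such that $L_{M'}$ is free on infinitely many generators and $L_M\to L_{M'}$ is surjective. In case \textup{(T)} with $k=\Q$, the algebra $M'$ is the minimal model of $\bigvee_jS^{|c_j|}$.
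\end{lemma}
\begin{proof}
Let $S=k\oplus\bigoplus_jk\,s_j$, with $|s_j|=|c_j|$, zero differential, and $s_js_{j'}=0$. Let $M'\to S$ be its minimal model. It has the same kind as $M$, and among its generators there are cocycles $w_j$ that are sent to the $s_j$. The Lie algebra $L_{M'}$ is free on elements $u_j$ dual to the $w_j$. In case (T), this is the computation of the homotopy Lie algebra of a wedge of spheres~\cite[\S 24]{fht}. In case (R), see~\cite{av86}.

The hypothesis on the products says that $s_j\mapsto c_j$ defines a morphism $S\to E/J$. The projection $E\to E/J$ is a surjective quasi-isomorphism. So the composite $M'\to S\to E/J$ lifts to $E$, one generator at a time, and we may choose the lift of $w_j$ to be $c_j$. Composing with $p$, we get $\psi\de M'\to M$ with $\psi(w_j)=p(c_j)$.

Choose a homogeneous element $\xi_j\in L_M$ that does not vanish on the linear part of $p(c_j)$. Its image in $L_{M'}$ does not vanish on $w_j$. Since $dw_j=0$, every decomposable element of $L_{M'}$ vanishes on $w_j$. As the degrees are distinct, the image of $\xi_j$ is a nonzero multiple of $u_j$ modulo decomposable elements. These images therefore generate $L_{M'}$.
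\end{proof}

\begin{lemma}\label{lem:loewy}
Let $(R,\m,k)$ be an artinian Gorenstein local ring and let $p=e(k[Y])$. Then $\m^p\neq0$.
\end{lemma}
\begin{proof}
We use homological degrees. Let $s_1,\dotsc,s_r$ be a regular system of parameters of $Q$, and put $F_i=Q[Y]/(s_1,\dotsc,s_i)$. Thus $H_\star(F_0)=R$ and $F_r=k[Y]$. Let $\n_i$ be the ideal of $F_i$ generated by $\n$ and $Y$. By minimality, $d(\n_i^p)\subset\n_i^{p+1}$.

The exact sequences
\[
0\to F_{i-1}\xrightarrow{\ s_i\ }F_{i-1}\to F_i\to0
\]
show by induction that $H_j(F_i)=0$ for $j>i$. Hence the connecting maps
\[
\delta_i\de H_i(F_i)\to H_{i-1}(F_{i-1})
\]
are injective. Let $z\in\n_i^p$ be a cycle of degree $i$, and lift it to $\tilde z\in\n_{i-1}^p$. Then $d\tilde z=s_iz'\in\n_{i-1}^{p+1}$ and $\delta_i[z]=[z']$. The initial form of $s_i$ is a polynomial variable of the associated graded algebra of $F_{i-1}$, so it is not a zero divisor. It follows that $z'\in\n_{i-1}^p$.

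Since $R$ is artinian, its codepth is $r$. By the definition of $p$, some nonzero class of $H_r(F_r)$ is represented in $\n_r^p$. Its image under $\delta_1\dotsm\delta_r$ is a nonzero element of $H_0(F_0)=R$. This element is represented in the degree zero part of $\n_0^p$, which is $\n^p$. So $\m^p\neq0$.
\end{proof}

\end{document}
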